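# Noisy matrix completion by convex relaxation at the optimal sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nuclear-norm regularized least squares estimates a μ-incoherent rank-$r$ matrix at the oracle error rate from $O(\mu rn\log n)$ noisy entries. This many entries are necessary even without noise. The condition number $\kappa$ plays no role, and the smallest nonzero singular value only has to exceed the spectral noise level by a constant factor. The best previous theorem required order $\kappa^4\mu^2r^2n\log^3n$ entries. This answers a question of Chen, Chi, Fan, Ma and Yan. We also obtain uniqueness, exact rank recovery, row and entry bounds, an extension to full-rank matrices, and the exact oracle constant after debiasing.

## 1. Introduction

### The problem

Fix $M\in\mathbb R^{n_1\times n_2}$ with singular values $\sigma_1\ge\sigma_2\ge\cdots$ and singular vectors $u_k,v_k$. Put $n=n_1+n_2$. Each position belongs to $\Omega$ independently with probability $p$, and we observe $Y=M+N$ on $\Omega$. The $N_{ij}$ are independent of each other and of $\Omega$, have mean zero, and satisfy
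$$\mathbb E|N_{ij}|^s\le(\sigma\sqrt s)^s\qquad(s\ge2).$$
They need not be symmetric or identically distributed. The standard convex estimator is
$$\hat Z\in\arg\min_Z\ \tfrac12\|P_\Omega(Z-Y)\|_F^2+\lambda\|Z\|_*,\tag{1}$$
where $P_\Omega$ sets the entries outside $\Omega$ to zero. Throughout, $\tau=\lambda/p>0$.

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{2,\infty}$ for the largest row length, $\|\cdot\|_\infty$ for the largest entry modulus, and $\circ$ for the entrywise product. The letter $C$ denotes absolute constants. A rank-$r$ matrix $M=U\Sigma V^T$ is *μ-incoherent* if $\|U\|_{2,\infty}^2\le\mu r/n_1$ and $\|V\|_{2,\infty}^2\le\mu r/n_2$. Its condition number is $\kappa=\sigma_1/\sigma_r$.

An oracle that knows the tangent space at $M$ has Frobenius error of order $\sigma\sqrt{nr/p}$ [2]. Does (1) attain this error with no more samples than noiseless recovery needs?

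### Best previous results

We state these for square matrices.

- Candès and Plan [2] proved stability of the constrained form of (1). For random noise their bound is of order $\sigma n^{3/2}$.
- Chen, Chi, Fan, Ma and Yan [3] proved the best guarantee for (1) known to me, shown in the table below. It is near-optimal for bounded $r$ and $\kappa$. They left open the optimal dependence on $r$ and $\kappa$, and the case of approximately low-rank matrices.
- The modified convex estimators of [5, 6] have error $\max(\sigma,\|M\|_\infty)\sqrt{nr/p}$, up to logarithms. This does not vanish with the noise. The nonconvex guarantee of [7] needs a sample size quadratic in $r$ and polynomial in $\kappa$.
- Without noise, order $\mu rn\log n$ samples are necessary [8]. Hariri [9] and Yan et al. [10] recently proved that they suffice, improving on Ding and Chen [11]. Cai, Lu and You [12] obtained nearly this rate for nonconvex exact recovery.

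The noiseless proofs in [9, 10] construct a dual certificate at the fixed matrix $M$. With noise, optimality must be certified at $\hat Z$, which depends nonlinearly on all the data.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $M$ have rank $r\ge1$ and be μ-incoherent, and put $\nu=\mu r/\min(n_1,n_2)$. Suppose
$$p\ge C\nu\log n,\qquad C\sigma\sqrt{n/p}\le\tau\le\sigma_r/2 .$$
With probability at least $1-n^{-10}$, the minimizer of (1) is unique, has rank $r$, and satisfies
$$\|\hat Z-M\|\le\tfrac54\tau,\qquad \|\hat Z-M\|_F\le2\tau\sqrt r,$$
$$\|\hat Z-M\|_{2,\infty}\le C\tau\sqrt{\nu\log n},\qquad \|\hat Z-M\|_\infty\le C\tau\nu\Big(\sqrt{\log n}+\frac{\tau}{\sigma_r}\log n\Big).$$

For square matrices and the usual choice $\tau\asymp\sigma\sqrt{n/p}$, the comparison up to constants is as follows.

| | Chen et al. [3] | Theorem 1 |
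|---|---|---|
| Sample size | $\kappa^4\mu^2r^2n\log^3n$ | $\mu rn\log n$ |
| Required $\sigma_r/\tau$ | $\kappa^2\sqrt{\mu r\log n}$ | $1$ |
| Frobenius error | $\kappa\tau\Vert M\Vert_F/\sigma_r$ | $\tau\sqrt r$ |
| Operator error | $\kappa\tau$ | $\tau$ |
| Minimizer | close to rank $r$ | unique, rank $r$ |

Thus the sample size matches the noiseless lower bound, and the Frobenius error matches the oracle.

Theorem 1 follows from a result with no rank assumption. Let $\delta_{ij}$ be the indicator of $(i,j)\in\Omega$, and set
$$H_{ij}=1-\delta_{ij}/p,\qquad W_{ij}=\delta_{ij}N_{ij}/p.$$
Let $\mathcal S_\tau$ denote soft thresholding of singular values at $\tau$.

**Theorem 2.** Let $M$ be any matrix with no singular value in $(\tau/2,3\tau/2)$. Let $\nu\ge1/n$ satisfy, for all $i,j$,
$$\sum_k\min(\sigma_k/\tau,1)\,u_k(i)^2\le\nu,\qquad \sum_k\min(\sigma_k/\tau,1)\,v_k(j)^2\le\nu.\tag{2}$$
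Suppose $p\ge C\nu\log n$ and $\tau\ge C\sigma\sqrt{n/p}$. With probability at least $1-n^{-10}$ the following hold.

(a) The minimizer is unique, and its rank is $\#\{k:\sigma_k>\tau\}$.

(b) The matrix $\hat E=W+H\circ(\hat Z-M)$ satisfies
$$\hat Z=\mathcal S_\tau(M+\hat E),\qquad\|\hat E\|\le\tau/4,\qquad\|\hat E-W\|\le C\tau\sqrt{\nu\log n/p}.$$

(c) $\|\hat Z-M\|\le\frac54\tau$ and $\|\hat Z-M\|_F^2\le9\sum_k\min(\sigma_k,\tau)^2$.

(d) Every row and column of $\hat Z-M$ has length at most $C\tau\sqrt{\nu\log n}$, and $\|\hat Z-M\|_\infty\le C\tau\nu\log n$.

Part (b) also determines the exact error of the debiased estimator of [4]. The corresponding result in [4] needs a sample size at least quadratic in $r$ and polynomial in $\kappa$.

**Corollary 3.** In Theorem 1, take $\tau=C\sigma\sqrt{n/p}$. Let the $N_{ij}$ have a common variance $\sigma_0^2>0$, with $\sigma=O(\sigma_0)$. Let $Z^{\rm d}$ be the best rank-$r$ approximation of $\hat Z+p^{-1}P_\Omega(Y-\hat Z)$. If $p/(\nu\log n)\to\infty$ and $\sigma_r/\tau\to\infty$, then
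$$\|Z^{\rm d}-M\|_F^2=(1+o_P(1))\,\sigma_0^2\,r(n_1+n_2-r)/p .$$

The constants are not optimized. Singular values close to $\tau$, where $\mathcal S_\tau$ is not smooth, are not covered. They are also excluded in [3].

### Method and credit

The starting idea comes from the analysis of nonconvex robust completion by Fu, Wang and Wei [1, Lemmas 4 and 5], which builds on [13, 14]. They expand the error of a rank truncation of $M+E$ in powers of $E$. Every term passes through the incoherent singular spaces of $M$, and no coefficient involves $\kappa$. They then apply $H\circ$ term by term. Their bound for each term is deterministic and requires $np\gtrsim\mu^2r^2$.

We expand soft thresholding in the same spirit and substitute the expansion into itself, until only $H$ and $W$ remain. Each occurrence of $H$ then has an incoherent factor of its own. Proposition 5, the main estimate, bounds every expression with this property. A convexity argument transfers the bounds to the exact minimizer.

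Choosing the moment order inversely to the degree is due to Candès and Tao [8], and is also used in [9, 10]. Lemma 4 adapts the graph-sum method of Mingo and Speicher [15]. Hariri [9] proves a closely related bound for cycles of frame vectors and combines it with a connectivity count in the noiseless problem. We count noise patterns by comparison with a small random matrix, following Bandeira and van Handel [16].

## 2. Normalization and words

Sections 2–7 prove Theorem 2. Rescale so that $\tau=1$. Since $\sigma$ is only an upper bound, we may assume $\sigma>0$. Put
$$\ell=\lceil\log n\rceil,\qquad m=12\ell,\qquad\alpha=\sqrt{m\nu/p},\qquad\beta=\sigma\sqrt{n/p}.$$
The hypotheses give $\alpha,\beta\le\varepsilon$, where $\varepsilon<1$ is a small absolute constant fixed in Section 6. In particular,
$$1/n\le\nu\le m\nu\le p\le1,\qquad n\ge\varepsilon^{-2}.$$

Through Section 6 we identify each $n_1\times n_2$ matrix $Z$ with its dilation $\left(\begin{smallmatrix}0&Z\\Z^T&0\end{smallmatrix}\right)$. The one exception is $H$. We fill its two diagonal blocks with additional independent variables, so that $H$ is symmetric with i.i.d. entries on and above the diagonal. This does not change $H\circ Z$ for a dilation $Z$.

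The pairs $(H_{ij},W_{ij})$, $i\le j$, are independent. For $k+s\ge1$, with $0^0=1$,
$$|\mathbb E H_{ij}^kW_{ij}^s|\le p^{1-k-s}\sigma^ss^{s/2}.\tag{3}$$
For $s\ge1$ this follows by conditioning on $\delta_{ij}$. For $s=0$ it follows from $\mathbb EH_{ij}=0$, $\mathbb EH_{ij}^2\le1/p$ and $|H_{ij}|\le1/p$. The moment vanishes if $s=1$ or $k+s=1$. If $s=0$, it does not depend on $(i,j)$.

Call a complex $n\times n$ matrix **flat** if it equals $FG^T$, where $F$ and $G$ have operator norm at most $1$ and rows of length at most $\sqrt\nu$. Any $Q$ with $\|Q\|\le\nu$ is flat, since $Q=(Q/\sqrt\nu)(\sqrt\nu I)$.

A **word** is a formal product of letters. A **letter** is one of the following:

1. a deterministic flat matrix;
2. the matrix $W$;
3. $H\circ X$, where $X$ is an anchored word.

A word is **anchored** if at least one of its own letters, not counting nested ones, is of type 1. For example, with $Q$ flat, $W(H\circ(QW))$ is a word but is not anchored.

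We write $L,S,K$ for the numbers of occurrences of flat matrices, of $W$ and of $H$, counted at all depths. The **size** is $L+S$. Transposes and adjoints of words are words with the same counts.

## 3. A deterministic graph sum

Let $\Gamma$ be a connected multigraph without bridges, with loops allowed. Suppose it has $e$ edges, a root $o$, and $v$ other vertices, called free. A labeling $\phi$ gives each free vertex a label in $[n]$. We are given the following data.

- Each free vertex $x$ has a weight $w_x:[n]\to\mathbb C$ with $|w_x|\le1$.
- Each half-edge at a free vertex has a matrix with $n$ rows, operator norm at most $1$, and row lengths at most $\sqrt\nu$. The label of the vertex selects one row.
- Each half-edge at $o$ has a fixed vector of length at most $\sqrt\nu$.

The two vectors on an edge have the same dimension, and the value of the edge is their bilinear dot product. Let $\operatorname{val}(\phi)$ be the product of all edge values and vertex weights.

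**Lemma 4.** We have $|\sum_\phi\operatorname{val}(\phi)|\le\nu^{e-v}$. If $v\nu\le1$, the sum over injective labelings has modulus at most $2^v\nu^{e-v}$.

*Proof.* We prove the first claim by induction on $e$. The case $e=0$ is trivial.

A loop has value at most $\nu$ in modulus. Delete it, extract a factor $\nu$, and absorb the rest into the weight of its vertex. At the root this is just a constant factor.

Suppose next that there is a cut vertex $x$. Write $\Gamma=\Gamma_1\cup\Gamma_2$, where the two parts meet only in $x$, both have edges, and $o\in\Gamma_1$. Both parts are connected and bridgeless. For each label of $x$, apply the induction hypothesis to $\Gamma_2$ rooted at $x$. Extract the resulting power of $\nu$, absorb the rest into the weight of $x$, and apply the hypothesis to $\Gamma_1$.

In the remaining case there are no loops or cut vertices. Choose an edge $e_0=\{o,t\}$. By the $st$-numbering theorem [17], the vertices can be ordered with $o$ first and $t$ last so that every other vertex has both an earlier and a later neighbor. Orient $e_0$ from $t$ to $o$ and all other edges forward. Since $e_0$ is not a bridge, $t$ has an incoming edge. Hence every free vertex has both incoming and outgoing edges.

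Let $a_\eta(i)$ be row $i$ of the matrix at half-edge $\eta$. To a free vertex $x$ associate the operator
$$A_x=\sum_iw_x(i)\Big(\bigotimes_{\eta\text{ out}}a_\eta(i)\Big)\Big(\bigotimes_{\eta\text{ in}}a_\eta(i)\Big)^T .$$
Consider the matrix whose $i$th row is the tensor product of the $a_\eta(i)$ over $d\ge1$ half-edges. Its Gram matrix is an entrywise product of $d$ positive semidefinite matrices, each with norm at most $1$ and diagonal at most $\nu$. Schur's inequality, $\|A\circ B\|\le\max_iA_{ii}\,\|B\|$ for $A\succeq0$, bounds the norm of this Gram matrix by $\nu^{d-1}$. Therefore $\|A_x\|\le\nu^{\deg(x)/2-1}$.

To compute the sum, start with the tensor product of the root vectors on the edges leaving $o$. Apply the operators $A_x\otimes I$ in order, and pair the result with the root vector on $e_0$. The modulus is at most
$$\nu^{\deg(o)/2}\prod_x\nu^{\deg(x)/2-1}=\nu^{e-v}.$$

For injective labelings, use Möbius inversion over partitions $\rho$ of the free vertices. Merging the blocks of $\rho$ preserves all hypotheses. The injective sum is thus bounded by
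$$\sum_\rho\nu^{e-|\rho|}\prod_{B\in\rho}(|B|-1)!=\nu^{e-v}\prod_{j=0}^{v-1}(1+j\nu)\le2^v\nu^{e-v}.\qquad\blacksquare$$

## 4. Moments of words

**Proposition 5.** Let $X_1,\dots,X_h$ be nonempty words, exactly $b$ of which are anchored. Let $L,S,K$ be their total counts, and suppose $L+S\le m$. Then for every $i\in[n]$,
$$\Big|\mathbb E\prod_{a=1}^h(X_a)_{ii}\Big|\le C^m(m\nu)^b\alpha^K\beta^S .$$

*Proof.* **Step 1: diagrams and patterns.** Draw a word as a path with a *flat edge* for each flat matrix and a *noise edge* for each $W$, in the order written. For each occurrence of $H\circ X$, add an *arc* joining the ends of the subpath of $X$. An entry of the word is the sum, over labels of the interior vertices, of the product of the matrix entries on all edges and arcs.

Identify the endpoints of all $h$ paths to one root, labeled $i$. Call noise edges and arcs *random edges*.

Group labelings by their *pattern* $\pi$, the partition of the vertices into classes with equal labels. Let $v$ be the number of classes other than that of the root. Note that $v\le m$.

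A *bundle* is the set of all random edges joining a given unordered pair of classes, possibly equal. Let $g$ be the number of nonempty bundles. Different bundles involve independent variables. So $\pi$ contributes only if every bundle has at least two members and no bundle has exactly one noise edge. We keep only these patterns. They satisfy
$$g\le(K+S)/2.\tag{4}$$
Put $w(\pi)=\prod s^{s/2}$, where the product runs over bundles and $s$ is the number of noise edges in the bundle.

**Step 2: the number of classes.** We claim
$$v\le g+L-K-b.\tag{5}$$
First consider the graph formed by the vertices and random edges of a single word. We show that the number of its components containing neither endpoint is $L-K-1$ if the word is anchored, and $L-K$ otherwise.

Argue by induction on the nesting. The two ends of a letter of type 2 or 3 are joined by a random edge. Such a letter contributes its own value of $L-K$. For type 3 this uses that the word inside is anchored. The $f$ letters of type 1 create $\max(f-1,0)$ further components. Adding these contributions gives the stated count.

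The random edges of the whole diagram therefore have $L-K-b+1$ components, including that of the root. Identifying vertices according to $\pi$ cannot increase this number. The quotient has $v+1$ vertices and $g$ distinct edges, which proves (5).

**Step 3: one pattern.** Let $g_0$ and $g_1$ count the bundles with a positive even number and an odd number of noise edges, respectively. Call these bundles *noisy*. Then $2g_0+3g_1\le S$.

Form a graph $\Gamma$ on the classes, using the $L$ flat edges and one dummy edge for each of the $g_1$ odd bundles. The flat and noise edges together form closed walks through the root. Hence all degrees in $\Gamma$ are even, and the noisy bundles connect its components.

Mark one end of each noisy bundle so that every component of $\Gamma$ not containing the root has a marked vertex. To do so, take a rooted spanning tree of the components whose edges are noisy bundles, and mark the child end of each tree bundle. Mark either end of the other noisy bundles. Let $d\le g_0+g_1$ be the number of marked classes other than the root.

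Fix the labels of these $d$ classes, in at most $n^d$ ways. The moment of a noisy bundle now depends on at most one free label. After division by its bound (3), it can be absorbed into a vertex weight. The moments of the other bundles are constants. The requirement that free labels avoid the fixed labels is also a vertex weight.

Merge the marked classes with the root. The resulting graph is connected and has even degrees, so it has no bridge. On a flat edge $FG^T$, use the rows of $F$ and $G$ as half-edge vectors. On a dummy edge, use the scalar $\sqrt\nu$ at a marked end and the constant scalar $n^{-1/2}$ at the other end. This is allowed because $\nu\ge1/n$. Each dummy edge has value $\sqrt{\nu/n}$, for which we compensate.

Apply Lemma 4 with $L+g_1$ edges and $v-d$ free vertices. The normalized sum for $\pi$ is at most
$$n^d\,(n/\nu)^{g_1/2}\,2^v\nu^{L+g_1-(v-d)}=2^v(n\nu)^{d+g_1/2}\nu^{L-v}\le2^m(n\nu)^{S/2}\nu^{L-v}.$$
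The product of the bounds (3) is $p^{g-K-S}\sigma^Sw(\pi)$. Put
$$t=L+S/2-v,\qquad u=K+S/2-g.$$
By (4) and (5), $u\ge K/2$ and $t-u\ge b$. Since $m\nu\le p\le1$, the contribution of $\pi$ has modulus at most
$$\begin{aligned}2^mw(\pi)\beta^S\nu^tp^{-u}&=2^mw(\pi)\beta^Sm^{-t}(m\nu)^{t-u}(m\nu/p)^u\\&\le2^m(m\nu)^b\alpha^K\beta^S\cdot w(\pi)\,m^{v-L-S/2}.\end{aligned}\tag{6}$$

**Step 4: summing over patterns.** It remains to prove
$$\sum_\pi w(\pi)\,m^{v(\pi)}\le C^mm^{L+S/2}.\tag{7}$$
Let $\gamma$ be standard normal. Independently, let $\eta$ equal $2$ with probability $1/3$ and $-1$ otherwise. Then $\mathbb E\eta=0$ and $\mathbb E\eta^s\ge2$ for all integers $s\ge2$. For a suitable absolute constant $c$, the variable $\xi=c\eta|\gamma|$ is therefore centered and sub-Gaussian, with $\mathbb E\xi^s\ge s^{s/2}$ for all integers $s\ge2$.

Let $\Xi$ be a symmetric $2m\times2m$ matrix with independent copies of $\xi$ on and above the diagonal. The standard bound $\mathbb P(\|\Xi\|>C(\sqrt m+x))\le4e^{-x^2}$ [18, Corollary 4.4.8] gives $\mathbb E\|\Xi\|^S\le(C\sqrt m)^S$, because $S\le m$.

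In each $X_a$, erase the operations $H\circ$, replace $W$ by $\Xi$, and replace each flat matrix by the $2m\times2m$ all-ones matrix. Call the result $\tilde X_a$. Then
$$\mathbb E\prod_a(\tilde X_a)_{11}\le(2m)^L(C\sqrt m)^S.$$
Expand the left side over partitions of the same vertex set as before. All terms are nonnegative. Each of our patterns has $(2m-1)\cdots(2m-v)\ge m^v$ labelings, and each labeling contributes at least $w(\pi)$. This proves (7). ∎

Define the norm
$$\|X\|_\sharp=\max\Big\{\frac{\|X\|_{2,\infty}}{\sqrt{m\nu}},\ \frac{\|X\|_\infty}{m\nu}\Big\}.$$

**Corollary 6.** Let $1\le k\le\ell$ and $q=\lceil\ell/k\rceil$. A nonempty word $X$ of size at most $3k$ satisfies
$$(\mathbb E\|X\|^q)^{1/q}\le C^k\alpha^K\beta^S.$$
If $X$ is anchored, the same bound holds for $\|X\|_\sharp$.

*Proof.* We have $\ell\le qk\le2\ell$. So each product used below has size at most $6qk\le m$, and $(nC^m)^{1/q}\le C_1^k$ for an absolute constant $C_1$.

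For the operator norm, use $\|X\|^{2q}\le\sum_i((XX^*)^q)_{ii}$ and Proposition 5 with $h=1$.

If $X$ is anchored, use $\|X\|_{2,\infty}^{2q}\le\sum_i((XX^*)_{ii})^q$ and Proposition 5 with $h=b=q$.

For the entries, write $X=X'FG^TX''$, where $FG^T$ is a letter of type 1. Then
$$\|X\|_\infty\le\|X'F\|_{2,\infty}\,\|X''^TG\|_{2,\infty}.$$
The matrix $FF^*$ is flat, so $X'(FF^*)X'^*$ is an anchored word. The row estimate therefore bounds the first factor in $L^{2q}$, and likewise the second. Apply Cauchy–Schwarz. ∎

## 5. Expanding soft thresholding

A *combination of mass at most $A$* is an integral against a deterministic complex measure of total variation at most $A$.

**Lemma 7.** There are a flat matrix $T_0$ and $j$-linear maps $T_j$, $j\ge1$, on complex matrices, depending only on $M$, with the following properties.

(i) $T_j(E_1,\dots,E_j)$ is a combination, of mass at most $8\cdot4^j$, of products $A_0E_1A_1\cdots E_jA_j$. Each $A_a$ is the identity or a flat matrix, and at least one is a flat matrix.

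(ii) The series $\Phi(E)=T_0+\sum_{j\ge1}T_j(E,\dots,E)$ is holomorphic for $\|E\|<1/2$, and $\|\Phi(E)\|\le6$ for $\|E\|\le1/4$.

(iii) If $E$ is a real dilation with $\|E\|\le1/4$, then $\Phi(E)=\mathcal S_1(M+E)-M$.

*Proof.* Let $c(x)=\max(-1,\min(x,1))$. On dilations, $\mathcal S_1(X)=X-c(X)$.

Define a measure $\omega$ to be $z\,dz/(2\pi i)$ on the unit circle and $-dy/(2\pi)$ on each of the lines $z=\pm1+iy$. For real $x\ne\pm1$, taking principal values at infinity,
$$\int\frac{d\omega(z)}{z-x}=x\mathbf 1_{|x|<1}+\tfrac12\operatorname{sign}(x-1)+\tfrac12\operatorname{sign}(x+1)=c(x).\tag{8}$$
For $j\ge1$, direct integration gives
$$\int z^{-j-1}d\omega=\mathbf 1_{j=1},\qquad\int|z|^{-j-1}d|\omega|\le2.\tag{9}$$

Every eigenvalue $x$ of $M$ has $|x|\le1/2$ or $|x|\ge3/2$. Hence $|z-x|\ge|z|/2\ge1/2$ on the support of $\omega$. So $R(z)=(zI-M)^{-1}$ satisfies $\|R(z)\|\le2/|z|$ there. Define $T_0=-c(M)$ and
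$$T_j(E_1,\dots,E_j)=-\int\big[RE_1R\cdots E_jR-z^{-j-1}E_1\cdots E_j\big]\,d\omega .$$
By (9), $T_j$ has multilinear norm at most $2(2^{j+1}+1)\le5\cdot2^j$. This proves (ii).

For (iii), write $\mathcal S_1(M+E)-M=E-c(M+E)$ and insert the Neumann series $(zI-M-E)^{-1}=\sum_jR(ER)^j$ into (8). By (9), the subtracted terms in the $T_j$ account exactly for the summand $E$.

For (i), let $F=|c(M)|^{1/2}$. Then $\|F\|\le1$, and by (2) its rows have length at most $\sqrt\nu$. If $|f|\le|c|$ on the spectrum of $M$, then $f(M)=(FD)F^T$ with $\|D\|\le1$, so $f(M)$ is flat. This applies to $T_0$. It also applies to $Q(z)=MR(z)/3$, because
$$|x/(z-x)|\le\min(2|x|,3)\le3|c(x)|.$$
Substitute $R(z)=z^{-1}(I+3Q(z))$ into $T_j$ and expand. The product containing no $Q(z)$ cancels. By (9), the rest has mass at most $2\cdot4^{j+1}$. ∎

## 6. Approximate solutions

The optimality condition for (1) is $E=W+H\circ(\mathcal S_1(M+E)-M)$. We solve it approximately, together with small perturbations of it. Let
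$$\mathcal B=\{0\}\cup\{\pm n^{-10}e_ie_j^T:\ i\le n_1,\ j\le n_2\},$$
viewed as dilations. For $B\in\mathcal B$, take the formal power series solution of $E=\zeta\,(W+B+H\circ\Phi(E))$. Its coefficients are defined by
$$\Delta_0^B=T_0,\qquad E_1^B=W+B+H\circ T_0,$$
and, for $k\ge1$,
$$\Delta_k^B=\sum_{j\ge1}\ \sum_{\substack{k_1+\dots+k_j=k\\k_a\ge1}}T_j(E_{k_1}^B,\dots,E_{k_j}^B),\qquad E_{k+1}^B=H\circ\Delta_k^B.$$
The matrix $\Delta_k^B$ is the $k$th Taylor coefficient of $\Phi(\sum_{a\le k}\zeta^aE_a^B)$. By Lemma 7(iii) and induction, all these matrices are real dilations.

Write $B=n^{-8}\varepsilon\,Q_B$. Then $\|Q_B\|\le1/n\le\nu$, so $Q_B$ is flat. Lemma 7(i) and induction give the following.

- $E_k^B$ is a combination of words of size at most $2k-1$.
- $\Delta_k^B$ is a combination of *anchored* words of size at most $2k+1$.
- In both, a word that uses $B$ exactly $J$ times has $K+S+J=k$ and carries an additional scalar $(n^{-8}\varepsilon)^J$.

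Apart from these scalars, the masses are at most $C^k$ for $k\ge1$. Indeed, the mass of $E_k^B$ is at most the $k$th coefficient of the solution of
$$x=\zeta\Big(2+\frac{8}{1-4x}\Big),\qquad x(0)=0,$$
which is analytic near $0$ by the implicit function theorem. The mass of $\Delta_k^B$ equals that of $E_{k+1}^B$.

For $1\le k\le\ell$ and $B\in\mathcal B$, consider the quantities
$$\|E_k^0\|,\qquad\|\Delta_k^0\|_\sharp,\qquad\frac\varepsilon\alpha\,\|E_k^0-\mathbf 1_{k=1}W\|,\qquad n^8\|E_k^B-E_k^0\|.\tag{10}$$
Every word in the third has $K\ge1$, and every word in the fourth has $J\ge1$. By Corollary 6 and Minkowski's inequality, each quantity has $L^q$ norm at most $(C_2\varepsilon)^k$. Here $q=\lceil\ell/k\rceil$, and $C_2\ge1$ is an absolute constant independent of $\varepsilon$.

Set $a=e^{14}C_2\varepsilon$, and fix $\varepsilon$ so that $a=e^{-20}/10$. By Markov's inequality, each quantity exceeds $a^k$ with probability at most $e^{-14kq}\le n^{-14}$. There are fewer than $n^4$ of them. Thus, with probability at least $1-n^{-10}$,
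$$\text{every quantity in (10) is at most }a^k.\tag{11}$$
The rest of the proof is deterministic on this event.

Let $E^B(\zeta)=\sum_{k=1}^\ell\zeta^kE_k^B$. For $|\zeta|\le e^{20}$, its norm is at most $2\sum_{k\ge1}10^{-k}<1/4$. So $\Phi(E^B(\zeta))$ is holomorphic and bounded by $6$ on that disc. Its Taylor coefficients of orders $k\le\ell$ are the $\Delta_k^B$.

Put $E^B=E^B(1)$ and $Z^B=\mathcal S_1(M+E^B)$. Cauchy's estimates give
$$\Big\|Z^B-M-\sum_{k=0}^{\ell-1}\Delta_k^B\Big\|\le6\sum_{k\ge\ell}e^{-20k}\le7n^{-20}.\tag{12}$$
The recursion gives $E^B=W+B+H\circ\sum_{k<\ell}\Delta_k^B$. Since $\|H\|_\infty\le1/p\le n$, it follows that
$$E^B=W+B+H\circ(Z^B-M)+\rho^B,\qquad\|\rho^B\|_F\le n^{-18}.\tag{13}$$
Finally, $\mathcal S_1$ is a proximal map and hence nonexpansive in Frobenius norm. So (11) gives
$$\|Z^B-Z^0\|_F\le n^{-7}.\tag{14}$$

## 7. Proof of Theorem 2

We return to $n_1\times n_2$ matrices. The objective in (1), divided by $p$, is
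$$f(Z)=\tfrac1{2p}\|P_\Omega(Z-Y)\|_F^2+\|Z\|_* .$$
It is coercive, so it has a minimizer. Let $\hat Z$ be any minimizer.

**Locating the minimizer.** The gradient of the quadratic term is $(Z-M)-H\circ(Z-M)-W$. Since $\mathcal S_1$ is the proximal map of the nuclear norm, $M+E^B-Z^B\in\partial\|Z^B\|_*$. Adding these and using (13) gives $B+\rho^B\in\partial f(Z^B)$. Consequently, for every $B\in\mathcal B$,
$$\langle B+\rho^B,\hat Z-Z^B\rangle\le f(\hat Z)-f(Z^B)\le0.$$
Let $\theta=\|\hat Z-Z^0\|_\infty$, and choose $B$ with $\langle B,\hat Z-Z^0\rangle=n^{-10}\theta$. By (13) and (14),
$$n^{-10}(\theta-n^{-7})\le n^{-18}(n\theta+n^{-7}).$$
Hence $\theta\le2n^{-7}$, and
$$\|\hat Z-Z^0\|_F\le2n^{-6}.\tag{15}$$

**Part (b).** The condition $0\in\partial f(\hat Z)$ says that $M+\hat E-\hat Z\in\partial\|\hat Z\|_*$. This is equivalent to $\hat Z=\mathcal S_1(M+\hat E)$. By (13) and (15), $\|\hat E-E^0\|\le3n^{-5}$. By (11), $\|E^0\|\le1/9$ and $\|E^0-W\|\le\alpha/\varepsilon$. Since $\alpha\ge n^{-1/2}$, part (b) follows.

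**Part (a).** Let $r=\#\{k:\sigma_k>1\}$. By Weyl's inequality, $M+\hat E$ has $r$ singular values at least $5/4$, and all the others are at most $3/4$. So every minimizer has rank $r$.

The quadratic term is strictly convex in $P_\Omega Z$. All minimizers therefore share the same $P_\Omega\hat Z$ and the same matrix
$$D=p^{-1}P_\Omega(Y-\hat Z)=M+\hat E-\hat Z.$$
Exactly $r$ singular values of $D$ equal $1$, and the others are smaller. Let $\hat U,\hat V$ contain the corresponding singular vectors. Then $D\in\partial\|Z\|_*$ holds exactly when $Z=\hat UA\hat V^T$ with $A$ symmetric positive semidefinite. So the set of minimizers is
$$\{\hat UA\hat V^T:\ A\succeq0,\ P_\Omega(\hat UA\hat V^T)=P_\Omega\hat Z\}.$$
The semidefinite cone contains no line. If there were two minimizers, the line through them would therefore reach a minimizer with $A$ singular. Its rank would be less than $r$, a contradiction.

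**Part (c).** We have $\|\hat Z-M\|\le\|\hat E\|+\|D\|\le5/4$. Let $M_r$ be the rank-$r$ truncation of $M$. Then $\hat Z-M_r$ has rank at most $2r$ and norm at most $7/4$. Thus
$$\|\hat Z-M\|_F\le\tfrac74\sqrt{2r}+\|M-M_r\|_F\le3\big(r+\|M-M_r\|_F^2\big)^{1/2}.$$

**Part (d).** Since $T_0$ is flat, $\|T_0\|_\sharp\le1$. By (11), (12), (15) and $\nu\ge1/n$, the dilation of $\hat Z-M$ has $\sharp$-norm at most $3$. ∎

## 8. Proofs of Theorem 1 and Corollary 3

Let $P_U,P_V$ be the projections onto the column and row spaces of $M$, and let $P_U^\perp,P_V^\perp$ be their complements.

**Proof of Theorem 1.** Incoherence implies (2), and $\sigma_r\ge2\tau$ gives the spectral gap. So Theorem 2 applies. Normalize $\tau=1$ and put $\Delta=\hat Z-M$. Since $\Delta$ has rank at most $2r$, we get $\|\Delta\|_F\le\frac54\sqrt{2r}\le2\sqrt r$.

Only the refined entry bound remains. The matrix $U^T\hat ZV$ has least singular value at least $\sigma_r-5/4\ge3\sigma_r/8$. Since $\hat Z$ has rank $r$, the Schur complement of this block vanishes. Therefore
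$$\Delta=P_U\Delta+P_U^\perp\Delta P_V+(P_U^\perp\Delta)\,V(U^T\hat ZV)^{-1}U^T\,(\Delta P_V^\perp).$$
By Theorem 2(c,d) and incoherence, the rows of $P_U^\perp\Delta$ and the columns of $\Delta$ and $\Delta P_V^\perp$ have length at most $C\sqrt{\nu\log n}$. The entries of the first two terms are thus at most $C\nu\sqrt{\log n}$ in modulus. Those of the third are at most $C\nu\log n/\sigma_r$. ∎

**Sharpness for this estimator.** In the setting of Theorem 1, part (b) gives $\sigma_k(\hat Z)\le\sigma_k-3\tau/4$ for $k\le r$. Hence $\|\hat Z-M\|\ge3\tau/4$ and $\|\hat Z-M\|_F\ge3\tau\sqrt r/4$.

Now let $M$ be a positive multiple of a block-diagonal matrix with $r$ equal square all-ones blocks, so that $\mu=1$. Then
$$\langle M-\hat Z,UV^T\rangle\ge\|M\|_*-\|\hat Z\|_*\ge3\tau r/4,$$
which forces $\|\hat Z-M\|_\infty\ge3\tau\nu/4$. So the entry bound is sharp in the worst case, up to its logarithmic factor.

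**Proof of Corollary 3.** Work on the event of Theorem 2. The matrix being truncated equals $M+\hat E$. Put $\Delta=Z^{\rm d}-M$ and $R=\hat E-\Delta$. Since $R$ is the truncation residual, $\|R\|\le\|\hat E\|$ and $\|\Delta\|\le2\|\hat E\|$.

Let $P'$ project onto the $r$-dimensional column space of $Z^{\rm d}$. From $(I-P')M=-(I-P')\Delta$ we get
$$\|P_U^\perp P'\|=\|P_U(I-P')\|\le\|\Delta\|/\sigma_r.$$
The same holds for the row spaces.

Let $P_TX=X-P_U^\perp XP_V^\perp$ be the projection onto the tangent space at $M$. The residual $R$ is orthogonal to $Z^{\rm d}$ on both sides, so
$$\|P_TR\|\le\|P_UR\|+\|RP_V\|\le2\|\Delta\|\,\|\hat E\|/\sigma_r.$$
Also, $P_U^\perp\Delta P_V^\perp=P_U^\perp P'\Delta P_V^\perp$ has norm at most $\|\Delta\|^2/\sigma_r$. Since $\Delta-P_T\hat E=P_U^\perp\Delta P_V^\perp-P_TR$, Theorem 2(b) gives
$$\|\Delta-P_TW\|\le8\|\hat E\|^2/\sigma_r+2\|\hat E-W\|=o(\tau).$$
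This matrix has rank at most $4r$, so its Frobenius norm is $o(\sigma_0\sqrt{nr/p})$.

Finally, $P_T$ is an orthogonal projection of rank $d=r(n-r)\ge nr/2$. Its diagonal entries in the basis of matrix units are at most $2\nu$. The entries of $W$ are independent and centered, with variance $\sigma_0^2/p$ and fourth moment at most $16\sigma^4/p^3$. Hence
$$\mathbb E\|P_TW\|_F^2=\frac{\sigma_0^2d}{p},\qquad\operatorname{Var}\|P_TW\|_F^2\le\frac{32\nu\sigma^4d}{p^3}+\frac{2\sigma_0^4d}{p^2}=O\Big(\frac{\sigma_0^4d}{p^2}\Big).$$
The hypotheses force $n\to\infty$, so $d\to\infty$. Chebyshev's inequality completes the proof. ∎

## References

1. Y. Fu, T. Wang, K. Wei. Fast and provable nonconvex robust matrix completion. arXiv:2601.07355, 2026.
2. E. Candès, Y. Plan. Matrix completion with noise. *Proc. IEEE* 98, 2010.
3. Y. Chen, Y. Chi, J. Fan, C. Ma, Y. Yan. Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. *SIAM J. Optim.* 30, 2020. arXiv:1902.07698.
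4. Y. Chen, J. Fan, C. Ma, Y. Yan. Inference and uncertainty quantification for noisy matrix completion. *PNAS* 116, 2019.
5. S. Negahban, M. Wainwright. Restricted strong convexity and weighted matrix completion: optimal bounds with noise. *JMLR* 13, 2012.
6. V. Koltchinskii, K. Lounici, A. Tsybakov. Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. *Ann. Statist.* 39, 2011.
7. R. Keshavan, A. Montanari, S. Oh. Matrix completion from noisy entries. *JMLR* 11, 2010.
8. E. Candès, T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inf. Theory* 56, 2010.
9. E. Hariri. Optimal matrix completion. arXiv:2611.40571, 2026.
10. H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu, B. Zhou. Achieving order-optimal matrix completion via nuclear norm minimization. arXiv:2612.05894, 2026.
11. L. Ding, Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. *IEEE Trans. Inf. Theory* 66, 2020.
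12. J.-F. Cai, X. Lu, J. You. Near-optimal nonconvex matrix completion. arXiv:2609.17048, 2026.
13. P. Jain, P. Netrapalli. Fast exact matrix completion with finite samples. COLT, 2015.
14. Y. Cherapanamjeri, K. Gupta, P. Jain. Nearly optimal robust matrix completion. ICML, 2017.
15. J. Mingo, R. Speicher. Sharp bounds for sums associated to graphs of matrices. *J. Funct. Anal.* 262, 2012.
16. A. Bandeira, R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.* 44, 2016.
17. A. Lempel, S. Even, I. Cederbaum. An algorithm for planarity testing of graphs. In *Theory of Graphs (Rome, 1966)*, 1967.
18. R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
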